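\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Def}{def}
\DeclareMathOperator{\Lim}{Lim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ip}{\boldsymbol{I}_p}
\newcommand{\Sweep}{\mathrm{Sweep}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\bx}{\boldsymbol{x}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{obs}{Observation}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{problem}{Problem}[section]

\begin{document}

\title{Oscillation on subspaces of separable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Banach spaces $X$ and $Y$ write $Y\to X$ if, for every finite partition of the unit sphere of $Y$ and every $\epsilon>0$, the $\epsilon$-neighbourhood of one of the parts contains the unit sphere of a subspace $(1+\epsilon)$-isomorphic to $X$. Gowers proved $c_0\to c_0$. Odell and Schlumprecht proved $\ell_2\not\to\ell_2$.

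\begin{thm*}
There is a reflexive space $Y$ with an unconditional basis for which $Y\to\ell_2$. Every Lipschitz function on its sphere is almost constant on the sphere of an isometric copy of $\ell_2$. (Theorem \ref{thm:reflexive}.)
\end{thm*}

\begin{thm*}
For infinite dimensional $X$, there is a separable $Y$ with $Y\to X$ if and only if $X$ embeds almost isometrically into $c_0$ or into an $\ell_p$-sum of finite dimensional spaces, $1\leq p<\infty$. For separable infinite dimensional $X$, the relation $X\to X$ holds if and only if $X$ embeds almost isometrically into $c_0$. (Theorems \ref{thm:targets} and \ref{thm:self}.)
\end{thm*}
\end{abstract}

\maketitle

\section{Basic notions and facts}

This section fixes the terminology and lists the results which will be quoted. The problems and their history are discussed in Section~\ref{sect:intro}.

Banach spaces are real, subspaces are closed and $S_X$ is the unit sphere of $X$. A number $n\in\omega$ is identified with $\{0,\dots,n-1\}$. For a subset $A$ of a Banach space $Y$ put $(A)_\epsilon=\{y\in Y\mid \dist(y,A)<\epsilon\}$.

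\begin{defin}
An {\em $\epsilon$-copy} of $X$ in $Y$ is the range of a linear map $T:X\to Y$ with $\|x\|\leq\|Tx\|\leq(1+\epsilon)\|x\|$ for all $x$. A {\em copy} is a $0$-copy. The space $X$ {\em embeds almost isometrically} into $Y$ if $Y$ contains an $\epsilon$-copy of $X$ for every $\epsilon>0$.
\end{defin}

\begin{defin}
We write $Y\to X$ if for all $\epsilon>0$, $n\in\omega$ and $\gamma:S_Y\to n$ there are $i\in n$ and an $\epsilon$-copy $X'$ of $X$ in $Y$ with
\[
S_{X'}\subseteq\bigl(\gamma^{-1}(i)\bigr)_\epsilon .
\]
We write $Y\Rightarrow X$ if $X'$ can always be taken to be a copy of $X$.
\end{defin}

Both relations persist when $Y$ is enlarged. If $Y\Rightarrow Z$ and $X$ embeds almost isometrically into $Z$, then $Y\to X$.

\begin{fact}\label{fact:osc}
Let $Y\to X$, let $K$ be a compact metric space and let $f:S_Y\to K$ be uniformly continuous. For every $\epsilon>0$ there is an $\epsilon$-copy $X'$ of $X$ in $Y$ for which $f(S_{X'})$ has diameter at most $\epsilon$. If $Y\Rightarrow X$, then $X'$ can be taken to be a copy.
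\end{fact}

To see this, pull back a finite partition of $K$ into sets of small diameter. As in \cite{HN}, a function $f:S_Y\to\R$ is called a {\em distortion} if its oscillations on the spheres of the infinite dimensional subspaces of $Y$ have a positive lower bound.

For $1\leq p<\infty$ let $C_p$ be the $\ell_p$-sum of a sequence of finite dimensional spaces which is dense in every Banach--Mazur compactum and repeats each term infinitely often. Every $\ell_p$-sum of a sequence of finite dimensional spaces embeds almost isometrically into $C_p$. Put $C_\infty=c_0$.

\begin{thm}[Gowers \cite{G1}]\label{thm:Gowers}
$c_0\Rightarrow c_0$.
\end{thm}

\begin{thm}[Odell--Schlumprecht \cite{OS}; see also \cite{Mau}]\label{thm:OS}
There are sets $A_0,A_1\subseteq S_{\ell_2}$ with $\dist(A_0,A_1)>0$, each of which is invariant under changes of signs of coordinates and has distance $0$ from the sphere of every infinite dimensional subspace of $\ell_2$.
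\end{thm}

\begin{thm}[Kalton--Werner \cite{KW}]\label{thm:KW}
Let $1<p\leq\infty$ and let $X$ be separable with no subspace isomorphic to $\ell_1$. Suppose that
\[
\limsup_n\|x+w_n\|=\bigl\|\bigl(\|x\|,\ \limsup_n\|w_n\|\bigr)\bigr\|_p
\]
for all $x\in X$ and all weakly null sequences $(w_n)$ in $X$. Then $X$ embeds almost isometrically into $C_p$.
\end{thm}

\begin{thm}[Martin \cite{Ma}; see Theorem 20.5 of \cite{Ke}]\label{thm:Martin}
A two player game of perfect information and length $\omega$, with moves in an arbitrary discrete set and with a Borel payoff set, is determined.
\end{thm}

\begin{fact}[James \cite{J}]\label{fact:James}
If $X$ has a subspace isomorphic to $\ell_1$, then $\ell_1$ embeds almost isometrically into $X$. The same holds for $c_0$.
\end{fact}

\begin{fact}[Krein--Krasnoselskii--Milman; Lemma 2.c.8 of \cite{LT}]\label{fact:KKM}
If $V$ is a finite dimensional and $W$ an infinite dimensional subspace of a Banach space, then $\dist(w,V)=1$ for some $w\in S_W$.
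\end{fact}

\section{Introduction}\label{sect:intro}

Milman's form \cite{Mi} of Dvoretzky's Theorem gives $Y\to\ell_2^n$ for every infinite dimensional $Y$ and every $n$. The first guess at an infinite dimensional version is $\ell_2\to\ell_2$, and Theorem \ref{thm:OS} refutes it. More generally, it is shown in \cite{OS} that every infinite dimensional space without a subspace isomorphic to $c_0$ has a {\em subspace} which carries a Lipschitz distortion. With Theorem \ref{thm:Gowers} this determines when Lipschitz functions can be stabilized inside every subspace. But the subspace carrying the distortion need not be the whole space, and the following problems are left open by these results.

\begin{problem}\label{prob:1}
Does Milman's theorem have an infinite dimensional version in some separable space, that is, is there a separable $Y$ with $Y\to\ell_2$? For which $X$ is there a separable $Y$ with $Y\to X$?
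\end{problem}

\begin{problem}\label{prob:2}
Does every infinite dimensional space without a subspace isomorphic to $c_0$ carry a Lipschitz distortion?
\end{problem}

\begin{problem}\label{prob:3}
Which separable spaces satisfy $X\to X$, as $c_0$ does?
\end{problem}

The wording of the problems is ours. As far as we know, the only infinite dimensional spaces $X$ known to admit a separable $Y$ with $Y\to X$ have been those supplied by Theorem \ref{thm:Gowers}. There are two closely related results. Nguyen Van Th\'e and Sauer \cite{NS}, completing work of Lopez-Abad and Nguyen Van Th\'e \cite{LN}, proved the oscillation stability of the Urysohn sphere and deduced that of the sphere of $C[0,1]$ as a metric space. The copies they obtain need not be spheres of linear subspaces. Bice, de Rancourt, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BRHK} obtain linear copies in a nonseparable space. They show that every uniformly continuous weak$^\ast$ Borel map from $S_{\ell_\infty}$ to a compact metric space is almost constant on the sphere of a copy of $\ell_\infty$, and that this fails without a definability assumption.

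We solve the three problems. For $1<p<\infty$ we define an explicit reflexive space $\Ip$ with an unconditional basis and prove $\Ip\Rightarrow\ell_p$. Hence the first question of Problem \ref{prob:1} has a positive answer and Problem \ref{prob:2} a negative one. In particular no equivalent norm on $\Ip$ is a distortion, although Fact \ref{fact:James} does not apply to this space. Theorems \ref{thm:targets} and \ref{thm:self} give the classifications asked for in Problems \ref{prob:1} and \ref{prob:3}.

The plan of the positive part is the one which Sauer \cite{Sa} used for Urysohn metric spaces and which goes back to \cite{LN}. An exact partition theorem is proved for an auxiliary object. A tree construction, combined with a finite approximation, places an isometric copy of the space close to the monochromatic part of that object. Universality then carries the whole configuration into the space of interest. In \cite{Sa} the tree is attached by means of a shortest path metric, which takes no account of linear relations. We use instead a norm on functions of intervals (Section \ref{sect:intervals}), in which overlapping errors are counted only once. The exact partition theorem is the determinacy of a game in which two players write down a vector (Section \ref{sect:game}). In Section \ref{sect:construction} a play is attached to every node of a tree. These plays are run against each other in such a way that their outcomes are close to the values of one linear isometry.

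Several other ingredients are borrowed. Games entered the Ramsey theory of Banach spaces with \cite{G2}, and Rosendal \cite{Ro} applied Borel determinacy there. Our rule for infinite plays is the parity condition of automata theory, see \cite{EJ}. A profile which rises and falls slowly, so that a shift hardly changes it, is a familiar device from \cite{G1} and \cite{BRHK}.

The necessary condition is derived in Sections \ref{sect:splitting} and \ref{sect:one}. For $p>1$ it rests on Theorem \ref{thm:KW}. The case $p=1$ needs a separate argument; compare \cite{GKL} for subspaces of $L_1$.

The spaces $\Ip$ contain $\ell_\infty^n$ for every $n$. We do not know whether a uniformly convex separable space $Y$ can satisfy $Y\to\ell_2$.

\section{Interval spaces}\label{sect:intervals}

Let $1\leq p<\infty$ and let $E\neq\{0\}$ be a Banach space. Let $\mathcal{I}$ be the set of intervals $[s,e]=\{s,s+1,\dots,e\}$ of $\omega$ with $s<e$.

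\begin{defin}
A finite set $Q\subseteq\mathcal{I}$ is {\em admissible} if any two of its members are disjoint or have the same left end. The space $\Ip(E)$ consists of the functions $z:\mathcal{I}\to E$ for which
\[
\|z\|=\sup\Bigl\{\Bigl(\sum_{I\in Q}\|z(I)\|^p\Bigr)^{1/p}\Bigm| Q\text{ admissible}\Bigr\}<\infty .
\]
We write $\Ip$ for $\Ip(\R)$.
\end{defin}

The norm dominates the supremum norm and is lower semicontinuous for pointwise convergence. Hence $\Ip(E)$ is a Banach space.

\begin{lem}\label{lem:reflexive}
If $E$ is separable, then so is $\Ip(E)$. The unit vectors form a $1$-unconditional basis of $\Ip$, and $\Ip$ is reflexive for $1<p<\infty$.
\end{lem}
\begin{proof}
Let $z\in\Ip(E)$ and let $z_m$ be its restriction to the intervals with left end at least $m$. Suppose that $\|z_m\|>\delta>0$ for all $m$. Then there are admissible sets $Q_0,Q_1,\dots$, each lying entirely to the right of the preceding one, with $\sum_{I\in Q_n}\|z(I)\|^p>\delta^p$. Their finite unions are admissible, contradicting $\|z\|<\infty$. Hence $\|z_m\|$ decreases to $0$. On the intervals with one fixed left end the norm is the $\ell_p$-norm. It follows that $z$ is the limit of its restrictions to finite sets.

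This gives separability and shows that the unit vectors form a $1$-unconditional basis of $\Ip$. The basis is boundedly complete, because $\Ip$ contains every function of finite norm. Disjointly supported vectors satisfy $\|\sum y_i\|^p\leq\sum\|y_i\|^p$, so the basis is shrinking if $p>1$. A space with a shrinking and boundedly complete basis is reflexive, see \cite{LT}.
\end{proof}

\begin{lem}\label{lem:estimate}
Let $t_0\leq t_1\leq\dots\leq t_M$ and $\eta\geq0$. Let $z$ be supported on a set of subintervals of $[0,M]$ with pairwise different left ends, and let $\|z([s,e])\|\leq\eta\,(t_e-t_s)^{1/p}$ on this set. Then $\|z\|\leq\eta\,(t_M-t_0)^{1/p}$.
\end{lem}
\begin{proof}
The members of an admissible subset of the support are pairwise disjoint. Hence their numbers $t_e-t_s$ add up to at most $t_M-t_0$.
\end{proof}

\section{A game}\label{sect:game}

Let $p$ and $E$ be as before, let $k\geq2$ be even and put $R=2k+5$. There are two players, I and II, and $R$ {\em levels} $1,\dots,R$. Player I {\em owns} the odd levels and player II the even ones.

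Before each move there is a current level $j$, a current {\em time} $t$ and a list of real {\em deadlines}
\[
1=T_0\geq T_1\geq\dots\geq T_{j-1}\geq t .
\]
At the start $j=1$ and $t=0$. The owner of $j$ moves. He first writes finitely many {\em marks}, possibly none, and then closes his move as follows.
\begin{enumerate}
\item If $j<R$ and $t<T_{j-1}$, he chooses a deadline $T_j$ with $t<T_j\leq T_{j-1}$, and the level becomes $j+1$.
\item Otherwise the time becomes $T_{j-1}$, this deadline is removed from the list, and the level becomes $j-1$.
\end{enumerate}
The play ends if the level becomes $0$. Note that the players alternate and that the time changes only when a move at level $R$ is closed.

The marks of a play are numbered $0,1,2,\dots$ in the order in which they are written. Let $\ell_i$ and $t_i$ be the level and the time at which mark $i$ is written. For marks $s<e$ put
\[
r[s,e]=\frac1k\max\Bigl\{0,\ \min\bigl\{k,\ R-1-\ell_s,\ R-1-\ell_e,\ \min_{s\leq i\leq e}(\ell_i-2)\bigr\}\Bigr\}.
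\]
When a player writes a mark $e$ he may declare one interval $[s,e]$ to be a {\em link}, provided that he wrote $s$ himself, that $s$ is not yet the left end of a link and that $r[s,e]>0$. He then gives the link a {\em label} $c\in E$ with $\|c\|\leq r[s,e]$.

\begin{obs}\label{obs:r}
\
\begin{enumerate}
\item A link contains no mark of level $1$ or $2$, and its two ends have level at most $R-2$.
\item If all marks in $[s,e]$ have level at least $k+3$, and $s$ and $e$ have level at most $k+4$, then $r[s,e]=1$.
\item Changing the level of each mark in $[s,e]$ by at most $3$ changes $r[s,e]$ by at most $3/k$.
\end{enumerate}
\end{obs}

\begin{defin}
The {\em outcome} of a play which ends is the vector $v\in\Ip(E)$ with $v([s,e])=(t_e-t_s)^{1/p}c$ if $[s,e]$ is a link with label $c$, and $v([s,e])=0$ if $[s,e]$ is not a link. An infinite play is {\em blamed} on the owner of the least level which occurs in it infinitely often.

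A strategy for one of the players {\em forces} the set $A\subseteq\Ip(E)$ if every play following it either ends with outcome in $A$ or is infinite and blamed on the other player. The set $A$ is {\em $k$-forceable} if I or II has a strategy which forces it.
\end{defin}

\begin{thm}\label{thm:determined}
For every $A\subseteq\Ip(E)$, the set $A$ or its complement is $k$-forceable.
\end{thm}
\begin{proof}
Let I win if the play ends with outcome in $A$ or is infinite and blamed on II. Continue the plays which end by dummy moves. Whatever $A$ is, the first alternative defines an open set of plays. The second defines a Boolean combination of finitely many $G_\delta$ sets. By Theorem \ref{thm:Martin} one of the players has a winning strategy. A winning strategy for I forces $A$, and one for II forces the complement of $A$.
\end{proof}

\section{A construction}\label{sect:construction}

We keep $p$, $E$, $k$ and $R$. A {\em board} is an unfinished play together with a strategy, for I or for II, which forces some set and has been followed so far. We take the side of the other player.

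The {\em height} corresponding to level $j$ is $j$ if the strategy is for I, and $j+1$ if it is for II. Thus on every board the strategy owns the odd heights and we own the even ones. A board is {\em waiting at height $i$} if it is our move, at height $i$, and we have not yet closed that move. On a waiting board we may write further marks whenever we wish. To {\em release} a board is to close our move and let the strategy make its next move.

\begin{lem}\label{lem:stage}
Let $F\neq\{0\}$ be a finite dimensional subspace of $E$. Let $H$ be a finite nonempty family of boards, all waiting at height $2$ and all having exactly $M$ marks. For $h\in H$ let $t^h$ be the time on $h$, let $0<\lambda^h\leq1-t^h$ and let $\xi^h\in S_F$.

Then the plays can be continued so that each $h$ is waiting at height $2$ at time $t^h+\lambda^h$, and all boards have the same number $M'$ of marks. Moreover there are numbers $0\leq\tau_M\leq\dots\leq\tau_{M'-1}\leq1$, a set $\mathcal{L}\subseteq\mathcal{I}$ of subintervals of $[M,M'-1]$ with pairwise different left ends, and linear maps $L_I:F\to E$ of norm at most $1$ for $I\in\mathcal{L}$, so that:
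\begin{enumerate}
\item[(a)] On every board $h$ we have $t_e-t_s=\lambda^h(\tau_e-\tau_s)$ for all $[s,e]\in\mathcal{L}$.
\item[(b)] All new links belong to $\mathcal{L}$. For $I\in\mathcal{L}$ let $c^h_I$ be its label on $h$, or $0$ if $I$ is not a link on $h$. Then $\|c^h_I-L_I\xi^h\|\leq3/k$.
\item[(c)] There is a set $\mathcal{K}\subseteq\mathcal{L}$ of pairwise disjoint intervals such that $\sum_{[s,e]\in\mathcal{K}}(\tau_e-\tau_s)=1$ and $L_I$ is the inclusion map for all $I\in\mathcal{K}$.
\end{enumerate}
\end{lem}
\begin{proof}
On board $h$ we replace each time $t$ by the {\em local time} $(t-t^h)/\lambda^h$. Let $D^h_i$ be the current deadline belonging to height $i$, in local time. The deadline $T_0$ becomes $D^h_0$ if the strategy of $h$ is for I and $D^h_1$ if it is for II. In both cases its value is at least $1$. Choose $\varphi^h\in F^\ast$ with $\|\varphi^h\|=\varphi^h(\xi^h)=1$, and write $r^h$ for the function $r$ of board $h$.

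We begin by writing mark $M$, without a link, on every board. Its level is $1$ or $2$. Hence every new link will lie to the right of $M$.

\smallskip
\noindent{\em Copying.}
Boards are released one at a time. Whenever the strategy of a board $h$ writes marks, we at once write equally many marks on each of the other boards, all of which are waiting. Suppose that the strategy of $h$ declares a link $I=[s,e]$ with label $c$. Then we put $I$ into $\mathcal{L}$ and define
\[
L_I\xi=\varphi^h(\xi)\,c .
\]
On each board $g\neq h$ with $r^g[s,e]>0$ we declare $I$ to be a link, with label
\begin{equation}\label{eq:label}
c^g_I=\min\Bigl\{1,\frac{r^g[s,e]}{r^h[s,e]}\Bigr\}\,L_I\xi^g .
\end{equation}
This is legal. Indeed $\|L_I\xi^g\|\leq r^h[s,e]$, so that $\|c^g_I\|\leq r^g[s,e]$. The mark $s$ was written by the strategy on $h$, and therefore by us on $g$. We use it as a left end only when the strategy of $h$ does, which happens at most once.

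\smallskip
\noindent{\em Two procedures.}
For even $i$ with $2\leq i\leq R-1$ we define procedures $\Sweep(i,b)$ and $\Step(i,b)$. Each starts with all boards waiting at height $i$ at a common local time less than $b$. Each stops with all boards waiting at height $i$ at local time $b$. The procedure $\Step(i,b)$ is called only if $b\leq D^h_{i-1}$ for all $h$. The procedure $\Sweep(i,b)$ is called only if $(i,b)=(2,1)$, or if $i\geq4$ and $b=D^h_{i-2}$ for all $h$.

\smallskip
$\Sweep(i,b)$: As long as the common local time $a$ is less than $b$, repeat the following. Release, one after the other, the boards $h$ with $D^h_{i-1}=a$. (For $i=2$ this does not occur if the strategy of $h$ is for II.) Such a board passes to height $i-1$. Because $a<b\leq D^h_{i-2}$, its strategy has to choose a new deadline $D^h_{i-1}>a$, and the board is waiting at height $i$ again. Then run $\Step(i,b')$ with
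\[
b'=\min\bigl\{b,\ \min_{h\in H}D^h_{i-1}\bigr\}.
\]

$\Step(i,b)$ for $i<R-1$: Release the boards one after the other, choosing on each the deadline $D^h_i=b$. The strategy chooses a deadline at height $i+1$, and the board is waiting at height $i+2$. Run $\Sweep(i+2,b)$. Now on every board the local time, $D^h_{i+1}$ and $D^h_i$ are all equal to $b$. Release the boards one after the other. Each passes to height $i+1$ and from there to height $i$.

If $i=k+4$ we do in addition the following. As the first action of the procedure we write a mark $s$ on every board, and as the last action a mark $e$. On each board $h$ we declare $[s,e]$ to be a link with label $\xi^h$. We put $[s,e]$ into $\mathcal{K}$ and into $\mathcal{L}$, with $L_{[s,e]}$ the inclusion map. On every board the marks $s$ and $e$ have height $k+4$ and the marks between them have height at least $k+4$. Hence this link is legal by Observation~\ref{obs:r}(2).

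\smallskip
$\Step(R-1,b)$: Treat the boards one after the other. Release the board with the deadline $D^h_{R-1}=b$. Whenever it is waiting at height $R+1$, release it again without writing anything. Stop when it is waiting at height $R-1$. Its local time is then $b$.

\smallskip
\noindent{\em The procedures stop.}
If the treatment of a board in $\Step(R-1,b)$ did not stop, then $R$ would be the least height occurring infinitely often on it. As $R$ is odd, the play would be blamed on the player following the strategy, which is impossible.

Suppose that all calls of $\Step(i,\cdot)$ stop and that a call of $\Sweep(i,b)$ does not. After each repetition of its loop the local time is less than $b$ and hence equal to some $D^h_{i-1}$. Since $H$ is finite, some board passes to height $i-1$ infinitely often. During the call it never passes to a smaller height. As $i-1$ is odd, this is again impossible. Hence all calls of $\Sweep(i,\cdot)$ stop and then, if $i\geq4$, so do those of $\Step(i-2,\cdot)$. By downward induction all calls stop.

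\smallskip
\noindent{\em Verification.}
Run $\Sweep(2,1)$. The boards are then in the required state. Let $\tau_M,\dots,\tau_{M'-1}$ be the local times of the new marks on one fixed board. Every new mark was either written by us on all boards, or by the strategy on exactly one board. It follows that the members of $\mathcal{L}$ have different left ends.

Outside the calls of $\Step(R-1,\cdot)$ all boards have the same local time. A mark written during such a call comes from a strategy, and has level at least $R-1$ on the board of that strategy. By Observation \ref{obs:r}(1) it is not an end of a member of $\mathcal{L}$. This proves (a).

Whenever a strategy writes at height $m$, every other board is waiting at height $m-1$ or $m+1$. The remaining new marks have the same height on all boards. So the heights of a new mark on two boards differ by at most $2$, and its levels by at most $3$. If $I=[s,e]$ was declared by the strategy of $h$, then $c^h_I=L_I\xi^h$. For $g\neq h$, Equation \eqref{eq:label} holds also when $r^g[s,e]=0$, and with Observation \ref{obs:r}(3) it gives
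\[
\|c^g_I-L_I\xi^g\|\leq\max\{0,\ r^h[s,e]-r^g[s,e]\}\leq3/k .
\]
For $I\in\mathcal{K}$ there is no error. This proves (b).

The period of local time taken by a call of $\Sweep(i,\cdot)$ is divided among its calls of $\Step(i,\cdot)$. For $i<R-1$, a call of $\Step(i,\cdot)$ takes the same period as its call of $\Sweep(i+2,\cdot)$. Hence the calls of $\Step(k+4,\cdot)$ follow one another and their periods tile $[0,1]$. This proves (c).
\end{proof}

Let $(F_n;n\in\omega)$ be nonzero finite dimensional subspaces of $E$ and let $X$ be their $\ell_p$-sum. For each $n$ let $\Xi_n\subseteq S_{F_n}$ and $\Theta_n\subseteq(0,1)$ be finite and nonempty. Let $\boldsymbol{P}_n$ be the finite set of all sequences
\[
\pi=\bigl((\theta_0,\xi_0),\dots,(\theta_n,\xi_n)\bigr)
\]
with $\xi_i\in\Xi_i$ for $i\leq n$, with $\theta_i\in\Theta_i$ for $i<n$ and with $\theta_n\in\Theta_n\cup\{1\}$. Together with the empty sequence, the sets $\boldsymbol{P}_n$ form a tree. Put
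\[
\lambda_i(\pi)=\theta_i\prod_{j<i}(1-\theta_j),\qquad\text{so that}\qquad
\sum_{i\leq n}\lambda_i(\pi)=1-\prod_{i\leq n}(1-\theta_i).
\]
The node $\pi$ is {\em terminal} if $\theta_n=1$. It then determines the unit vector
\[
x_\pi=\bigl(\lambda_0(\pi)^{1/p}\xi_0,\dots,\lambda_n(\pi)^{1/p}\xi_n,0,0,\dots\bigr)\in X .
\]

\begin{thm}\label{thm:tree}
Let $A_0,\dots,A_{q-1}$ be $k$-forceable subsets of $\Ip(E)$, with $q\geq1$. There is a linear isometry $J$ of $X$ into $\Ip(E)$ such that
\[
\dist(Jx_\pi,A_l)\leq3/k\quad\text{for all terminal $\pi$ and all $l\in q$.}
\]
\end{thm}
\begin{proof}
We construct a board $(l,\pi)$ for each $l\in q$ and each node $\pi$. For the empty sequence start a play with a strategy forcing $A_l$. If the strategy is for I, let it make its first move. These $q$ boards are waiting at height $2$ at time $0$ and have no links. Write marks without links until they all have the same number of marks.

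At stage $n$ take, for each $l\in q$ and $\pi\in\boldsymbol{P}_n$, a duplicate of the board belonging to $l$ and the predecessor of $\pi$. Apply Lemma \ref{lem:stage} to the family of all these duplicates. Use $F=F_n$, and on the duplicate for $(l,\pi)$ use the number $\lambda_n(\pi)$ and the last vector $\xi_n$ of $\pi$. The result is the board $(l,\pi)$, whose time is $\sum_{i\leq n}\lambda_i(\pi)$. Denote the sets given by the lemma by $\mathcal{L}_n$ and $\mathcal{K}_n$. Different stages use disjoint sets of marks, so the symbols $\tau_i$ and $L_I$ are unambiguous.

For a finitely supported $x=(x_n)\in X$ define
\[
Jx([s,e])=(\tau_e-\tau_s)^{1/p}L_{[s,e]}x_n\quad\text{for }[s,e]\in\mathcal{L}_n,
\]
and let $Jx$ vanish on all other intervals. The map $J$ is linear. Assign the number $\sum_{j<n}\|x_j\|^p+\tau_i\|x_n\|^p$ to each mark $i$ of stage $n$, and $0$ to the initial marks. With these numbers Lemma \ref{lem:estimate} gives $\|Jx\|\leq\|x\|$. The sets $\mathcal{K}_0\cup\dots\cup\mathcal{K}_n$ are admissible, so (c) gives $\|Jx\|\geq\|x\|$. Thus $J$ extends to an isometry on $X$.

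Let $\pi\in\boldsymbol{P}_n$ be terminal. The board $(l,\pi)$ is waiting at height $2$ at time $1$. When we close our move the play ends, either at once or after one more move at level $1$, in which no link can be declared. Its outcome $v$ is in $A_l$. By (a) and (b) the vector $v-Jx_\pi$ is supported on $\mathcal{L}_0\cup\dots\cup\mathcal{L}_n$, and for $I=[s,e]\in\mathcal{L}_j$ with $j\leq n$
\[
\|(v-Jx_\pi)(I)\|=(t_e-t_s)^{1/p}\,\|c_I-L_I\xi_j\|\leq\frac3k\,(t_e-t_s)^{1/p}.
\]
Here the times and labels are those of this play. Lemma \ref{lem:estimate} yields $\|v-Jx_\pi\|\leq3/k$.
\end{proof}

\section{Finite approximations}

Let $X$ be as in the preceding section.

\begin{lem}\label{lem:net}
For every $\delta>0$ the sets $\Xi_n$ and $\Theta_n$ can be chosen so that every $x\in S_X$ has distance less than $\delta$ from some $x_\pi$ with $\pi$ terminal.
\end{lem}
\begin{proof}
Put $\eta=\delta/3$. Let $\Xi_n$ be $\eta$-dense in $S_{F_n}$ and let $\Theta_n$ be $\eta^p2^{-n-2}$-dense in $[0,1]$. It suffices to approximate a finitely supported $x\in S_X$ within $2\eta$.

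Let $x_n$ be its last nonzero coordinate and write $x_i=\mu_i^{1/p}\zeta_i$ with $\zeta_i\in S_{F_i}$ for $i\leq n$. Put $\vartheta_i=\mu_i/(\mu_i+\dots+\mu_n)$. Then $\vartheta_n=1$ and $\mu_i=\vartheta_i\prod_{j<i}(1-\vartheta_j)$. Choose a terminal $\pi\in\boldsymbol{P}_n$ with $\|\xi_i-\zeta_i\|\leq\eta$ and $|\theta_i-\vartheta_i|\leq\eta^p2^{-i-2}$ for all $i\leq n$.

Changing a single $\vartheta_i$ by $d$ leaves the earlier weights fixed, changes $\mu_i$ by at most $d$, and changes the later weights by at most $d$ in total. Hence $\sum_i|\lambda_i(\pi)-\mu_i|\leq\eta^p$. Because $|a^{1/p}-b^{1/p}|^p\leq|a-b|$ for $a,b\geq0$, it follows that $\|x-x_\pi\|\leq2\eta$.
\end{proof}

With $\delta=1/k$ we obtain from Theorem \ref{thm:tree}:

\begin{cor}\label{cor:common}
If $A_0,\dots,A_{q-1}$ are $k$-forceable, then there is a copy $X'$ of $X$ in $\Ip(E)$ with $S_{X'}\subseteq(A_l)_{4/k}$ for all $l\in q$.
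\end{cor}

\section{Oscillation stability theorems}

\begin{thm}\label{thm:main}
Let $1\leq p<\infty$ and let $X$ be the $\ell_p$-sum of a sequence of nonzero finite dimensional subspaces of a Banach space $E$. Then $\Ip(E)\Rightarrow X$.
\end{thm}
\begin{proof}
Let $\gamma:S_{\Ip(E)}\to q$ and $\epsilon>0$ be given. Choose an even $k$ with $8/k\leq\epsilon$ and put $B_l=\bigl(\gamma^{-1}(l)\bigr)_{4/k}$ for $l\in q$.

Suppose that the complements of all the sets $B_l$ are $k$-forceable. By Corollary \ref{cor:common} some unit vector $y$ has distance less than $4/k$ from each of these complements. For $l=\gamma(y)$ this contradicts the definition of $B_l$.

Hence by Theorem \ref{thm:determined} some $B_l$ is $k$-forceable. Corollary \ref{cor:common}, applied to this one set, gives a copy $X'$ of $X$ with
\[
S_{X'}\subseteq(B_l)_{4/k}\subseteq\bigl(\gamma^{-1}(l)\bigr)_\epsilon . \qedhere
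\]
\end{proof}

The case $E=\R$, together with Lemma \ref{lem:reflexive} and Fact \ref{fact:osc}, gives:

\begin{thm}\label{thm:reflexive}
For $1<p<\infty$ the space $\Ip$ is reflexive, has a $1$-unconditional basis and satisfies $\Ip\Rightarrow\ell_p$. For every Lipschitz function $f:S_{\Ip}\to\R$ and every $\epsilon>0$ there is a subspace isometric to $\ell_p$ on whose sphere the oscillation of $f$ is at most $\epsilon$. In particular $\Ip$ carries no Lipschitz distortion.
\end{thm}

\begin{cor}\label{cor:universal}
$C[0,1]\Rightarrow C_p$ for all $1\leq p\leq\infty$.
\end{cor}
\begin{proof}
For $p<\infty$ the space $\Ip(C_p)$ is separable and $\Ip(C_p)\Rightarrow C_p$. For $p=\infty$ we have Theorem \ref{thm:Gowers}. By the Banach--Mazur theorem $C[0,1]$ contains a copy of every separable space.
\end{proof}

\section{Splitting the norm}\label{sect:splitting}

We turn to the converse. A seminorm on $X$ has {\em finite rank} if it is continuous and its kernel has finite codimension. A norm $N$ on $\R^2$ is {\em absolute} if $N(s,t)=N(|s|,|t|)$ and $N(1,0)=N(0,1)=1$. Such a norm is nondecreasing in $|s|$ and in $|t|$.

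\begin{defin}\label{defin:split}
The space $X$ {\em splits along} the absolute norm $N$ if there are seminorms $\alpha_j$ of finite rank, seminorms $\beta_j$ and numbers $0<\epsilon_j\leq1$ tending to $0$, such that for all $x\in X$
\[
\bigl|N(\alpha_j(x),\beta_j(x))-\|x\|\bigr|\leq\epsilon_j\|x\|
\qquad\text{and}\qquad\lim_{j\to\infty}\beta_j(x)=0 .
\]
\end{defin}

Note that then $\alpha_j,\beta_j\leq2\|\cdot\|$. Hence $\beta_j\to0$ and $\alpha_j\to\|\cdot\|$ uniformly on compact sets.

\begin{lem}\label{lem:split}
If $Y$ is separable, $X$ is infinite dimensional and $Y\to X$, then $X$ splits along some absolute norm.
\end{lem}
\begin{proof}
Let $Y_0\subseteq Y_1\subseteq\cdots$ be finite dimensional subspaces with union dense in $Y$. Let $(\varphi_i)$ be functionals with $\|y\|=\sup_i|\varphi_i(y)|$ for all $y\in Y$. Put
\[
a_n(y)=\max_{i\leq n}|\varphi_i(y)|,\qquad b_n(y)=\dist(y,Y_n).
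\]
For $y\in S_Y$ let $\Sigma(y)$ be the closure of $\{(a_n(y),b_n(y))\mid n\in\omega\}$. This defines a Lipschitz map from $S_Y$ to the compact space of nonempty closed subsets of $[0,1]^2$ with the Hausdorff metric. By Fact \ref{fact:osc} and compactness there are $(1/j)$-copies $X_j=T_jX$ of $X$ and a closed set $\Sigma$ such that $\Sigma(y)$ tends to $\Sigma$, uniformly for $y\in S_{X_j}$, as $j\to\infty$. Because $a_n(y)$ increases and $b_n(y)$ decreases with $n$:
\begin{equation}\label{eq:chain}
\text{there are no $(a,b),(a',b')\in\Sigma$ with $a<a'$ and $b<b'$.}
\end{equation}

Choose $u_j\in S_{X_j}$, and then $n_j$ with $a_{n_j}(u_j)>1-1/j$ and $b_{n_j}(u_j)<1/j$. By Fact \ref{fact:KKM} there is $v_j\in S_{X_j}$ with $a_{n_j}(v_j)=0$ and $b_{n_j}(v_j)=1$. After passing to a subsequence,
\[
N(s,t)=\lim_j\|su_j+tv_j\|
\]
exists for all real $s,t$. The values of $a_{n_j}$ and $b_{n_j}$ at $su_j+tv_j$ tend to $|s|$ and $|t|$. Hence $N(s,t)\geq\max\{|s|,|t|\}$, so that $N$ is a norm, and $(|s|,|t|)/N(s,t)\in\Sigma$ for $(s,t)\neq(0,0)$. Now \eqref{eq:chain} shows that $N$ is absolute. Also $\Sigma$ contains $\Gamma=\{(a,b)\in[0,1]^2\mid N(a,b)=1\}$.

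Let $(a,b)\in\Sigma$. If $N(a,b)<1$, then $(a+d,b+d)\in\Gamma$ for some $d>0$. If $N(a,b)>1$, then $a,b>0$ and $(a,b)/N(a,b)\in\Gamma$. Both cases contradict \eqref{eq:chain}. Hence $\Sigma=\Gamma$, and therefore
\[
\sup\bigl\{|N(a_n(y),b_n(y))-1|\bigm| n\in\omega,\ y\in S_{X_j}\bigr\}\longrightarrow0 .
\]
The space $X$ is separable. Let $(x_i)$ be dense in it and choose $m_j$ with $b_{m_j}(T_jx_i)\leq1/j$ for all $i\leq j$. The seminorms $\alpha_j=a_{m_j}\circ T_j$ and $\beta_j=b_{m_j}\circ T_j$, for large $j$, are as required.
\end{proof}

\begin{lem}\label{lem:lp}
Let the infinite dimensional space $X$ split along $N$. For every finite dimensional $V\subseteq X$ and $\delta>0$ there is a subspace $W$ of finite codimension such that for all $x\in V$ and $w\in W$
\begin{equation}\label{eq:orth}
\bigl|\,\|x+w\|-N(\|x\|,\|w\|)\bigr|\leq\delta(\|x\|+\|w\|).
\end{equation}
Moreover $N$ is the $\ell_p$-norm for some $1\leq p\leq\infty$.
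\end{lem}
\begin{proof}
For $w\in\ker\alpha_j$ we have $\alpha_j(x+w)=\alpha_j(x)$ and
\[
\bigl|\beta_j(x+w)-\|w\|\bigr|\leq\beta_j(x)+\epsilon_j\|w\| .
\]
Hence $W=\ker\alpha_j$ satisfies \eqref{eq:orth} when $j$ is large.

Write $s\oplus t=N(s,t)$ for $s,t\geq0$. Given $\delta$, choose a unit vector $x$, a subspace $W$ for the span of $x$, a unit vector $w\in W$, a subspace $W'$ for the span of $x$ and $w$, and a unit vector $w'\in W\cap W'$. For fixed $r,s,t\geq0$ the number $\|rx+sw+tw'\|$ is within $O(\delta)$ of both $(r\oplus s)\oplus t$ and $r\oplus(s\oplus t)$. So $\oplus$ is associative.

We finish with the argument of Bohnenblust \cite{Bo}. Let $d_n=1\oplus\dots\oplus1$ with $n\geq1$ terms. Then $d_{m+n}=d_m\oplus d_n$ and, by homogeneity, $d_{mn}=d_md_n$. The sequence is nondecreasing and $1\leq d_2\leq2$. Hence $d_n=n^{1/p}$ for some $1\leq p\leq\infty$. If $p<\infty$, then $N(m^{1/p},n^{1/p})=(m+n)^{1/p}$, and $N$ is the $\ell_p$-norm by homogeneity and continuity. If $p=\infty$, then $N(1,1)=1$, and $N$ is the maximum norm by monotonicity.
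\end{proof}

\begin{lem}\label{lem:pbig}
If $1<p\leq\infty$ and the separable infinite dimensional space $X$ splits along the $\ell_p$-norm, then $X$ embeds almost isometrically into $C_p$.
\end{lem}
\begin{proof}
The distance from a weakly null sequence to a subspace of finite codimension tends to $0$. So \eqref{eq:orth} implies the identity in Theorem \ref{thm:KW}.

It remains to exclude a subspace isomorphic to $\ell_1$. If there is one, Fact \ref{fact:James} gives a $\delta$-copy $T\ell_1$ in $X$ for each $\delta>0$. Let $x=Te_0$ and let $W$ be as in \eqref{eq:orth} for the span of $x$. There is a unit vector $u\in\ell_1$ with $u_0=0$ and $w=Tu\in W$. Then
\[
2\leq\|x+w\|\leq(2^{1/p}+2\delta)(1+\delta),
\]
which is false for small $\delta$.
\end{proof}

\section{The case $p=1$}\label{sect:one}

Let $X$ split along the $\ell_1$-norm, with $\alpha_j$, $\beta_j$ and $\epsilon_j$ as in Definition~\ref{defin:split}. We will show that suitable differences $\alpha_m-\alpha_k$ are close to seminorms. For a seminorm $\nu$ and a finite family $(x_i)$ put
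\[
\Def(\nu;(x_i))=\sum_i\nu(x_i)-\nu\Bigl(\sum_ix_i\Bigr)\geq0 .
\]
Fix a free ultrafilter $\mathcal{U}$ on $\omega$. All limits in this section are taken along $\mathcal{U}$. For a bounded sequence $\bx=(x^m)$ in $X$ let $\|\bx\|$, $\alpha_j(\bx)$ and $\beta_j(\bx)$ be the limits of $\|x^m\|$, $\alpha_j(x^m)$ and $\beta_j(x^m)$ over $m$, and put
\begin{gather*}
\alpha_\infty(\bx)=\lim_j\alpha_j(\bx),\qquad
\alpha_\Delta(\bx)=\lim_m\alpha_m(x^m),\\
\rho(\bx)=\tfrac12\lim_m\lim_n\|x^m-x^n\| .
\end{gather*}
The sequence $\bx$ converges along $\mathcal{U}$ in the finite dimensional space $X/\ker\alpha_j$. Hence
\begin{equation}\label{eq:diff}
\lim_m\lim_n\alpha_j(x^m-x^n)=0,\quad
\lim_m\lim_n\beta_j(x^m-x^n)=2\rho(\bx)+O(\epsilon_j).
\end{equation}
The constants in $O(\cdot)$ depend only on bounds for the norms of the vectors involved.

\begin{lem}\label{lem:identities}
For all $u\in X$ and all bounded sequences $\bx$:
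\begin{enumerate}
\item $\lim_m\lim_n\|u+x^m-x^n\|=\|u\|+2\rho(\bx)$.
\item $\lim_j\beta_j(\bx)=\|\bx\|-\alpha_\infty(\bx)=\rho(\bx)$.
\item $\alpha_\Delta(\bx)-\alpha_\infty(\bx)=\lim_m\lim_n\alpha_m(x^m-x^n)$. In particular $\alpha_\Delta-\alpha_\infty$ is a seminorm on the space of bounded sequences.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:diff} the left side is $\alpha_j(u)+2\rho(\bx)+O(\beta_j(u)+\epsilon_j)$ for every $j$. Let $j$ tend to infinity.

(2) The first equality is clear. Call this number $b$. From \eqref{eq:diff} and the triangle inequality for $\beta_j$ we get $b\geq\rho(\bx)$. For fixed $u$ and $j$,
\[
\lim_n\|u-x^n\|\geq\alpha_j(u)-\alpha_j(\bx)+\beta_j(\bx)-\beta_j(u)-O(\epsilon_j).
\]
Hence $\lim_n\|u-x^n\|\geq\|u\|-\|\bx\|+2b$. Putting $u=x^m$ and taking the limit over $m$ gives $\rho(\bx)\geq b$.

(3) Call the right side $\sigma$. The triangle inequality gives $\sigma\geq\alpha_\Delta(\bx)-\alpha_\infty(\bx)$. For fixed $m$, item (1) with $u=x^m$ and \eqref{eq:diff} give
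\[
\lim_{n'}\lim_n\beta_m(x^m+x^{n'}-x^n)=\|x^m\|+2\rho(\bx)-\alpha_m(x^m)+O(\epsilon_m).
\]
The left side is at most $\beta_m(\bx)+\lim_n\beta_m(x^m-x^n)$. Taking the limit over $m$ and using item (2),
\[
\lim_m\lim_n\beta_m(x^m-x^n)\geq\|\bx\|+\rho(\bx)-\alpha_\Delta(\bx).
\]
The left side of this inequality equals $2\rho(\bx)-\sigma$. Hence
\[
\sigma\leq\alpha_\Delta(\bx)-\|\bx\|+\rho(\bx)=\alpha_\Delta(\bx)-\alpha_\infty(\bx). \qedhere
\]
\end{proof}

\begin{lem}\label{lem:defect}
Let $k,q\in\omega$. For $\mathcal{U}$-almost all $m$, all $x_1,\dots,x_q\in X$ satisfy
\[
\Def(\alpha_k;(x_i))\leq\Def(\alpha_m;(x_i))+3\epsilon_k\sum_i\|x_i\| .
\]
\end{lem}
\begin{proof}
Otherwise choose, for almost every $m$, a counterexample $(x^m_i)$ with $\sum_i\|x^m_i\|=1$, and put $x^m_i=0$ for the other $m$. The sequences $\bx_i=(x^m_i)_m$ satisfy $\sum_i\|\bx_i\|=1$ and, by Lemma \ref{lem:identities}(3),
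\begin{equation}\label{eq:contra}
\Def(\alpha_k;(\bx_i))\geq\Def(\alpha_\Delta;(\bx_i))+3\epsilon_k
\geq\Def(\alpha_\infty;(\bx_i))+3\epsilon_k .
\end{equation}
Put $y=\sum_ix_i^{m_i}$ and $y'=\sum_ix_i^{n_i}$, and let $\Lim$ stand for the iterated limit $\lim_{m_1}\lim_{n_1}\cdots\lim_{m_q}\lim_{n_q}$. Applying Lemma \ref{lem:identities}(1) $q$ times gives $\Lim\|y-y'\|=2\sum_i\rho(\bx_i)$. For every $j$,
\[
\Lim\alpha_j(y)=\alpha_j\Bigl(\sum_i\bx_i\Bigr),\qquad\Lim\alpha_j(y-y')=0,
\]
and $\Lim\beta_j(y)=\Lim\beta_j(y')$. Hence $\Lim\beta_j(y)\geq\sum_i\rho(\bx_i)-O(\epsilon_j)$. With Lemma \ref{lem:identities}(2) we obtain
\[
\Lim\|y\|\geq\alpha_\infty\Bigl(\sum_i\bx_i\Bigr)+\sum_i\rho(\bx_i)=1-\Def(\alpha_\infty;(\bx_i)).
\]
On the other hand,
\[
\Lim\|y\|\leq\alpha_k\Bigl(\sum_i\bx_i\Bigr)+\sum_i\beta_k(\bx_i)+\epsilon_k
\leq1-\Def(\alpha_k;(\bx_i))+2\epsilon_k .
\]
These two inequalities contradict \eqref{eq:contra}.
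\end{proof}

\begin{lem}\label{lem:increment}
For every $k$ there are arbitrarily large $m$ for which some seminorm $\nu$ of finite rank satisfies $|\alpha_m-\alpha_k-\nu|\leq8\epsilon_k\|\cdot\|$.
\end{lem}
\begin{proof}
Because $\alpha_k$ has finite rank, there are finitely many functionals $\psi_1,\dots,\psi_q\leq\alpha_k$ with $\max_l\psi_l\geq\alpha_k-\epsilon_k\|\cdot\|$. Let $m$ be as in Lemma \ref{lem:defect} for this $q$.

Let $(x_i)$ be a finite family of any size. Assign to each $i$ an index $l$ for which $\psi_l(x_i)$ is largest, and let $x'_l$ be the sum of the $x_i$ assigned to $l$. Then
\[
\sum_i\alpha_k(x_i)\leq\sum_l\psi_l(x'_l)+\epsilon_k\sum_i\|x_i\|
\leq\sum_l\alpha_k(x'_l)+\epsilon_k\sum_i\|x_i\| .
\]
Also $\Def(\alpha_m;(x'_l))\leq\Def(\alpha_m;(x_i))$ and $\sum_l\|x'_l\|\leq\sum_i\|x_i\|$. So the inequality of Lemma \ref{lem:defect} holds for all finite families, with $4$ in place of $3$. For $g=\alpha_m-\alpha_k$ this says that the function
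\[
\nu_0(x)=\inf\Bigl\{\sum_i\bigl(g(x_i)+4\epsilon_k\|x_i\|\bigr)\Bigm|x=\sum_ix_i\Bigr\},
\]
where the sums are finite, satisfies $g\leq\nu_0\leq g+4\epsilon_k\|\cdot\|$. Being subadditive, even and positively homogeneous, $\nu_0$ is a seminorm.

Let $\nu$ be the supremum of all functionals $\psi$ with $\psi\leq\alpha_m$ and $\psi\leq\nu_0+4\epsilon_k\|\cdot\|$. It is a seminorm of finite rank and $\nu\leq g+8\epsilon_k\|\cdot\|$. Given $x$, choose a functional $\chi\leq\nu_0$ with $\chi(x)=\nu_0(x)$. Since $\chi\leq\alpha_m+4\epsilon_k\|\cdot\|$, the Hahn--Banach theorem gives $\chi=\psi+\psi'$ with $\psi\leq\alpha_m$ and $\|\psi'\|\leq4\epsilon_k$. This $\psi$ takes part in the supremum. Hence $\nu(x)\geq\nu_0(x)-4\epsilon_k\|x\|\geq g(x)-4\epsilon_k\|x\|$.
\end{proof}

\begin{thm}\label{thm:pone}
If $X$ splits along the $\ell_1$-norm, then $X$ embeds almost isometrically into $C_1$.
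\end{thm}
\begin{proof}
Let $0<\delta<1$. By Lemma \ref{lem:increment} there are $k_0<k_1<\cdots$ with $8\sum_i\epsilon_{k_i}<\delta$, and seminorms $\nu_i$ of finite rank with
\[
|\alpha_{k_{i+1}}-\alpha_{k_i}-\nu_i|\leq8\epsilon_{k_i}\|\cdot\| .
\]
Because $\alpha_{k_i}(x)$ tends to $\|x\|$,
\[
\Bigl|\alpha_{k_0}(x)+\sum_i\nu_i(x)-\|x\|\Bigr|\leq\delta\|x\|\quad\text{for all }x\in X .
\]
Give $X/\ker\alpha_{k_0}$ and the spaces $X/\ker\nu_i$ the norms induced by these seminorms. The quotient maps embed $X$ into the $\ell_1$-sum of these finite dimensional spaces, with constant at most $(1+\delta)/(1-\delta)$.
\end{proof}

\section{The characterizations}

\begin{thm}\label{thm:targets}
For an infinite dimensional Banach space $X$ the following are equivalent.
\begin{enumerate}
\item $Y\to X$ for some separable Banach space $Y$.
\item $C[0,1]\to X$.
\item $X$ embeds almost isometrically into $C_p$ for some $1\leq p\leq\infty$.
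\end{enumerate}
\end{thm}
\begin{proof}
Item (3) implies item (2) by Corollary \ref{cor:universal}, and item (2) implies item (1). If item (1) holds, then $X$ is separable and splits along an $\ell_p$-norm by Lemmas \ref{lem:split} and \ref{lem:lp}. Item (3) follows from Lemma \ref{lem:pbig} if $p>1$ and from Theorem \ref{thm:pone} if $p=1$.
\end{proof}

In item (2) the space $C[0,1]$ can be replaced by any separable space containing a copy of it, for example by the Gurarij space.

\begin{thm}\label{thm:self}
A separable infinite dimensional Banach space $X$ satisfies $X\to X$ if and only if it embeds almost isometrically into $c_0$.
\end{thm}
\begin{proof}
Let $X$ embed almost isometrically into $c_0$, and let $\gamma:S_X\to n$ and $\delta>0$ be given. The space $X$ has a subspace isomorphic to $c_0$, see \cite{LT}, and so by Fact \ref{fact:James} it contains a $\delta$-copy $Tc_0$. Apply Theorem \ref{thm:Gowers}, with tolerance $\delta$, to the function $z\mapsto\gamma(Tz/\|Tz\|)$ on $S_{c_0}$. The resulting copy of $c_0$ contains a $\delta$-copy $Z$ of $X$. Then $TZ$ is a $(2\delta+\delta^2)$-copy of $X$, and its sphere lies in $\bigl(\gamma^{-1}(i)\bigr)_{2\delta(1+\delta)}$ for some $i$. Hence $X\to X$.

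Conversely let $X\to X$. By Theorem \ref{thm:targets} it suffices to show that there is no isomorphic embedding $T$ of $X$ into $C_p$ with $p<\infty$. Suppose that there is one. The map
\[
\Phi:S_{C_p}\to S_{\ell_2},\qquad\Phi(y)=\bigl(\|y_n\|^{p/2}\bigr)_{n\in\omega},
\]
is a Lipschitz map into $S_{\ell_p}$ followed by the Mazur map, and hence is uniformly continuous. With $A_0$ and $A_1$ from Theorem \ref{thm:OS} define the bounded and uniformly continuous function
\[
f(x)=\dist\bigl(\Phi(Tx/\|Tx\|),A_0\bigr),\qquad x\in S_X .
\]
Let $X'\subseteq X$ be infinite dimensional and let $\eta>0$. By the usual gliding hump argument there is a normalized block sequence $(u_i)$ in $C_p$ such that every unit vector in its closed span $U$ is within $\eta$ of $S_{TX'}$. On $S_U$ we have
\[
\Phi\Bigl(\sum_ia_iu_i\Bigr)=\sum_i|a_i|^{p/2}\,\Phi(u_i).
\]
The vectors $\Phi(u_i)$ are disjointly supported. So every unit vector of their closed span is obtained from an element of $\Phi(S_U)$ by changing signs of coordinates. Hence $\Phi(S_U)$ has distance $0$ from both $A_0$ and $A_1$. As $\eta$ was arbitrary, the oscillation of $f$ on $S_{X'}$ is at least $\dist(A_0,A_1)$. This holds for every $X'$, in contradiction to Fact \ref{fact:osc}.
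\end{proof}

Thus $C[0,1]\Rightarrow\ell_2$ while $C[0,1]\not\to C[0,1]$, although by \cite{NS} the sphere of $C[0,1]$ is oscillation stable as a metric space. The same two relations hold for the Gurarij space.

\end{document}
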